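\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\s}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\q}{\mathsf q}
\DeclareMathOperator{\trace}{trace}

\begin{document}
\title[Biharmonic hypersurfaces in spheres]{Biharmonic hypersurfaces in spheres with at most four principal curvatures or of dimension at most ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper biharmonic hypersurface of $\s^{m+1}$ is an open part of a small hypersphere or of a generalized Clifford torus if it has at most four distinct principal curvatures, or if $m\le 10$. This settles the classification conjecture of Balmu\c s, Montaldo and Oniciuc up to dimension ten. Neither completeness nor constancy of the mean curvature is assumed.
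\end{abstract}
\maketitle

\section{Introduction}

A map $\phi$ between Riemannian manifolds is \emph{biharmonic} if it is critical for $\frac12\int|\tau(\phi)|^2$, where $\tau(\phi)$ is the tension field. A non-minimal submanifold with biharmonic inclusion is called \emph{proper biharmonic}. The known proper biharmonic hypersurfaces of the unit sphere $\s^{m+1}$ are the open parts of
$$\s^m(1/\sqrt2)\quad\text{and}\quad \s^{m_1}(1/\sqrt2)\times\s^{m_2}(1/\sqrt2),\qquad m_1+m_2=m,\ m_1\ne m_2 .$$
We call them \emph{standard}. Balmu\c s, Montaldo and Oniciuc \cite{BMO} proved that there are no others with at most two distinct principal curvatures, and conjectured that there are no others at all.

Most later work concerns the weaker assertion that the mean curvature is constant (CMC). This was proved for $m\le5$ \cite{CMO,BMO2,GLV,FHZ} and for three distinct principal curvatures \cite{Fu,AFO}. Criteria valid in all dimensions were recently given in \cite{FHY,W1}. The classification itself is a case of the Chern problem for CMC hypersurfaces. It was obtained for $m=2$ in \cite{CMO} and for compact hypersurfaces with $m=3$ in \cite{BMO2}. For three distinct principal curvatures and $m\ge4$ it follows by combining \cite{Fu,AFO} with \cite{ABSW,IIU}. For large mean curvature there are gap theorems \cite{N,FHY}. We prove the following.

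\begin{theorem}\label{main}
Let $M^m$, $m\ge2$, be a connected proper biharmonic hypersurface immersed in $\s^{m+1}$. Then $M$ is standard in each of the following cases:
\begin{itemize}
\item[a)] $M$ has at most four distinct principal curvatures at each point;
\item[b)] $m\le10$;
\item[c)] at each point some principal curvature has multiplicity at least $m-d$, where $d(d+3)\le2m$;
\item[d)] at one point, some principal curvature in the direction of the mean curvature vector is at least $1$.
\end{itemize}
\end{theorem}

For $m\ge11$ we do not prove the full conjecture.

The preliminary section collects the identities we use. The next two sections contain reductions for which we know no reference in the required generality. In the third we obtain the CMC property by studying the complex poles of the differential system of \cite{FHZ,FHY,W1}. An analysis of poles was used for biharmonic surfaces in \cite{W2}. In the fourth we make the maximum principle available for local hypersurfaces and prove d). The idea of replacing compactness of $M$ by compactness of a space of jets appears, for minimal hypersurfaces of $\s^4$, in Qian and Tao \cite{QT}.

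The classification occupies the last two sections. In the fifth we prove b), by combining the method of Peng and Terng \cite{PT} with a sharp inequality for cubic forms. In the sixth we prove c) and a).

\section{Preliminaries}

\subsection{Biharmonic hypersurfaces}
Let $A$ be the shape operator, $h=mH=\trace A$, and $\Delta=\trace\nabla^2$. A hypersurface of $\s^{m+1}$ is biharmonic if and only if
$$\Delta h=(|A|^2-m)h,\qquad 2A\nabla h+h\nabla h=0$$
(see \cite{BMO}). Thus the proper biharmonic CMC hypersurfaces are, for a suitable unit normal, those with $h>0$ constant and $|A|^2=m$. We call these \emph{admissible}. They are real analytic.

\begin{theorem}[\cite{BMO,IIU}]\label{known}
A proper biharmonic hypersurface of $\s^{m+1}$ is standard if it has at most two distinct principal curvatures, or if its principal curvatures are constant.
\end{theorem}

\subsection{The identities of Simons and Peng--Terng}
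On an admissible hypersurface put
$$B=A^2-I,\quad T=\nabla A,\quad t=|T|^2,\quad f=\trace A^3,\quad D=m|B|^2-\langle A,B\rangle^2\ge0 .$$
Let $U=\nabla^2A$ and let $W$ be its symmetrization. We use an orthonormal basis of principal directions, with principal curvatures $\lambda_i$. Put $\q(a,b,c)=2(a^2+b^2+c^2)-(a+b+c)^2$, $\q_{ijl}=\q(\lambda_i,\lambda_j,\lambda_l)$ and $\sigma_{ijl}=\lambda_i+\lambda_j+\lambda_l$. The tensor $T$ is symmetric. Differentiating $\trace A$ and $|A|^2$, and using the Ricci identity, we have
\begin{gather}
\sum_iT_{iij}=\sum_i\lambda_iT_{iij}=\sum_iU_{iijj}=0,\qquad \sum_i\lambda_iU_{iijj}=-\sum_{i,l}T_{ilj}^2,\label{traces}\\
U_{iijj}-U_{jjii}=(\lambda_i-\lambda_j)(1+\lambda_i\lambda_j)=\lambda_jB_{ii}-\lambda_iB_{jj}.\label{ricci}
\end{gather}
It follows that $|U|^2=|W|^2+\frac32D$ and
\begin{gather}
\Delta A=hB,\qquad t=-h\langle A,B\rangle=h(h-f),\qquad \sum_lW_{ijll}=\tfrac h2B_{ij},\label{simons}\\
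\Delta f=3h|B|^2+2\sum\sigma_{ijl}T_{ijl}^2,\qquad
\sum_i\lambda_if_{ii}=3D+\sum(3-\q_{ijl})T_{ijl}^2.\label{hessf}
\end{gather}
The Peng--Terng formula \cite{PT,XX} reads $\frac12\Delta t=|U|^2+\sum(m+3+h\sigma_{ijl}-\q_{ijl})T_{ijl}^2$. As $\Delta t=-h\Delta f$, it becomes
\begin{equation}\label{PT}
\sum(\q_{ijl}-2h\sigma_{ijl}-m-3)T_{ijl}^2=|W|^2+\tfrac32D+\tfrac32h^2|B|^2 .
\end{equation}

\subsection{Principal curvatures of constant multiplicity}
Let $\lambda$ be a principal curvature of constant multiplicity on an open set, with eigendistribution $V$. Let $N$ be $(\lambda-A)^{-1}$ on $V^\perp$ and zero on $V$, and write $T(X,Z)=(\nabla_ZA)X$. For a unit section $X$ of $V$, differentiating $AX=\lambda X$ shows that the $V^\perp$-component of $\nabla_ZX$ is $NT(X,Z)$, and that
\begin{equation}\label{second}
\langle(\nabla^2_{Z,Z}A)X,X\rangle=\nabla^2\lambda(Z,Z)-2\langle NT(X,Z),T(X,Z)\rangle .
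\end{equation}
If $\dim V\ge2$, then $V$ is integrable, its leaves are open parts of round spheres, $\lambda$ is constant on them, and $T(X,X')=\langle X,X'\rangle\nabla\lambda$ on $V$ (see \cite{CR}). A function $\psi$ constant on the leaves then satisfies
\begin{equation}\label{leafhess}
\nabla^2\psi(X,X)=-\langle\nabla\psi,N\nabla\lambda\rangle .
\end{equation}

\section{The mean curvature of biharmonic hypersurfaces in spheres}

Case b) of the next proposition will be needed in Section 6.

\begin{proposition}\label{ode}
Let real functions $\kappa,\lambda_j,\omega_j$, $1\le j\le n$, satisfy on an interval
\begin{equation}\label{system}
\lambda_j'=(\kappa-\lambda_j)\omega_j,\qquad \omega_j'=-\omega_j^2-\kappa\lambda_j-1,
\end{equation}
and one of the following conditions:
\begin{itemize}
\item[a)] $3\kappa+\sum\lambda_j=0$ and $\kappa''+\kappa'\sum\omega_j=(\kappa^2+\sum\lambda_j^2-n-1)\kappa$;
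\item[b)] $\kappa+\sum\lambda_j$ is a positive constant and $\kappa^2+\sum\lambda_j^2=n+1$.
\end{itemize}
Then $\kappa$ is constant. In case b) the $\lambda_j$ are constant too.
\end{proposition}

\begin{proof}
Let $(\gamma,\bt,\bn)\in SO(3)$ solve $\gamma'=\bt$, $\bt'=\kappa\bn-\gamma$, $\bn'=-\kappa\bt$, with parameter $s$. For any vector $a$, the pair $(\omega,\lambda)=(\langle a,\bt\rangle,-\langle a,\bn\rangle)/\langle a,\gamma\rangle$ solves \eqref{system}. So our pairs come from nonzero \emph{real} vectors $a_j$. Put $y_j=\langle a_j,\gamma\rangle$.

The trace relation $c\kappa+\sum\lambda_j=\mathrm{const}$, with $c=3$ or $1$, makes the frame an integral curve of a rational vector field $Z$ on $SO(3,\C)$. The remaining condition is a polynomial equation $\mathcal P=0$ in the pairs. In case b), $\mathcal P=\kappa^2+\sum\lambda_j^2-n-1$. In case a) we have $3\kappa'=\sum(\lambda_j-\kappa)\omega_j$, and one more differentiation gives
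$$\mathcal P=\kappa'\sum\omega_j+\sum(\kappa-\lambda_j)\omega_j^2-\kappa\Big(3\kappa^2+2\sum\lambda_j^2-2n-3\Big).$$
If $p\ge1$ pairs equal $(\omega,\lambda)$ and the others vanish, the top homogeneous part of $\mathcal P$ equals $\frac{p\lambda}9\big((p^2-9)\omega^2+p(p+6)\lambda^2\big)$ in case a) and $p(p+1)\lambda^2$ in case b). Hence:
\begin{itemize}
\item[$(*)$] this part is nonzero when $\lambda\ne0$ and $\omega/\lambda\in\{0,\ii,-\ii\}$.
\end{itemize}
Also $\mathcal P\ne0$ when all the pairs equal $(0,\ii)$, or all equal $(0,-\ii)$.

\emph{Step 1. Along a nonconstant meromorphic arc of frames, tangent to $Z$ and with $\mathcal P=0$, the function $\kappa$ has no pole.} Suppose it has one at the origin.

Assume first that $\gamma$ is finite there. Let $J=\{j:y_j(0)=0\}$ and $p=|J|$. If $\bt$ has a pole, its leading coefficient $\bt_0$ is null and orthogonal to $\gamma(0)$, and that of $\bn$ is $\pm\ii\bt_0$. For $j\in J$ we have $\langle a_j,\bt_0\rangle\ne0$, since otherwise the real vector $a_j$ would be a multiple of $\bt_0$. The pairs with $j\in J$ therefore have a common leading term, with $\omega/\lambda=\pm\ii$, and dominate the others. By $(*)$, $J$ is empty. But then $\kappa=O(|\bt|)$, so $ds$ and $\kappa\,ds$ are holomorphic, because $\bt\,ds=d\gamma$. The linear equations of the frame then exclude a pole of $\bt$.

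So the frame is holomorphic, and so are $ds$ and $\kappa\,ds$. With $s(0)=0$ we get $\kappa\sim bs^{\rho-1}$, where $b\neq0$ and $0<\rho<1$. For $j\in J$ write $a_j=\alpha_j\bt(0)+\beta_j\bn(0)$. If $\alpha_j=0$, then $\lambda_j\sim-\rho(\rho+1)b^{-1}s^{-\rho-1}$, and such terms cannot cancel in the trace relation. We may thus take all $\alpha_j=1$. Then $s\omega_j\to1$ and
$$-s\lambda_j=\beta_j-\frac b\rho\Big(1+\frac{\beta_j^2}{\rho+1}\Big)s^\rho+o(s^\rho).$$
The trace relation gives $(c\rho+p)(\rho+1)+\sum\beta_j^2=0$. In case b), $\sum\beta_j^2=0$, which is impossible. In case a), the second order equation gives $\sum\beta_j^2=(\rho-1)(\rho-2+p)$, so $4\rho^2+2p\rho+2=0$, which is also impossible.

Assume next that $\gamma$ has a pole. After a real rotation, $\eta=1/(\gamma_1+\ii\gamma_2)$ and $\xi=\pm\ii\gamma_3\eta$ vanish at the origin. They are local coordinates on the projective closure $\mathcal Q$ of the complex sphere. Let $(\omega,\lambda)$ be the pair of the null vector $(1,\ii,0)$, so that $1+\omega^2+\lambda^2=0$. For a suitable sign, the derivatives of $\eta$ along $\bt,\bn$ are $-\eta\omega,\eta\lambda$, and those of $\xi$ are $\eta\lambda,\eta\omega$. By \eqref{system}, $\kappa=\lambda-\eta\,d\lambda/d\eta$. Thus $\lambda\sim b\eta^{-\rho}$ with $\rho>0$, and
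$$\kappa\sim(1+\rho)\lambda,\qquad \omega\sim\pm\ii\lambda,\qquad \xi/\eta\sim-\lambda/\omega .$$
If $a_j$ is not parallel to $(0,0,1)$, then $\eta y_j$ is a polynomial in $\xi,\eta$ with nonzero constant term, so $\lambda_j\sim\lambda$. Otherwise $\lambda_j=\lambda-\eta\omega/\xi=o(\lambda)$. This contradicts the trace relation.

\emph{Step 2.} The Zariski closure $\Sigma$ of the real trajectory is irreducible, tangent to $Z$, and contained in $\{\mathcal P=0\}$. If it is a curve, $\kappa$ is constant by Step 1. Otherwise it is a surface, and $\gamma:\Sigma\to\mathcal Q$ is dominant, since the frames of an algebraic curve form a curve.

If $\kappa$ is nonconstant, it has a pole along a prime divisor of the normalization of $\mathcal Q$ in $\C(\Sigma)$. This divisor lies over a curve $\Gamma\subset\mathcal Q$. By Step 1 the foliation defined by $Z$ is tangent to the divisor, so the limiting direction of $\bt$ is tangent to $\Gamma$. Consider a general point of $\Gamma$.

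If $\Gamma=\{y_j=0\}$, the pairs of the vectors parallel to $a_j$ have $\lambda\to\infty$ and $\omega/\lambda\to0$, and the others are bounded. This contradicts $(*)$. If $\Gamma$ is the conic at infinity $\eta=0$, then $\omega/\lambda=-d\eta/d\xi\to0$. All the pairs tend to the same limit $(0,\pm\ii)$, where $\mathcal P\neq0$.

For any other $\Gamma$, the vector $\bt$ has a pole. So $\Gamma$ has null tangents and is a line $\gamma_0+z\bt_0$. The top part of $\mathcal P$ then vanishes at the pairs $(1,\pm\ii)\langle a_j,\bt_0\rangle/\langle a_j,\gamma_0+z\bt_0\rangle$. If some $\langle a_j,\bt_0\rangle\ne0$, we contradict $(*)$ by letting $z$ tend to the zero of its denominator. If not, the real vectors $a_j$ are parallel. All the pairs then coincide, $\lambda\to\infty$, and $\omega^2+\lambda^2=|a_1|^2/y_1^2-1$ is bounded, again contradicting $(*)$. Hence $\kappa$ is constant.

Finally, in case b) we now have $\lambda_j-\kappa=c_j/y_j$ with real constants $c_j$, and $\sum c_j^2/y_j^2$ is constant. The $y_j$ are real trigonometric polynomials of degree at most one in $\sqrt{1+\kappa^2}\,s$. Two of them with a common nonreal zero are real multiples of each other. So poles, real or not, cannot cancel in the sum, and each $c_j/y_j$ is constant.
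\end{proof}

\begin{theorem}\label{cmc}
A connected proper biharmonic hypersurface of $\s^{m+1}$ is admissible.
\end{theorem}

\begin{proof}
Suppose $\nabla h\not\equiv0$. Along a suitable gradient line of $h$, the nonconstant function $\kappa=-h/2$, the other $n=m-1$ principal curvatures $\lambda_j$, and the principal curvatures $\omega_j$ of the level sets of $h$ in $M$ satisfy \eqref{system} and a). This is the reduction in \cite{FHZ}, \cite[Section 2]{FHY} and \cite[Section 2]{W1}. It contradicts Proposition \ref{ode}.
\end{proof}

\section{The maximum principle and the largest principal curvature}

After an isometry and a stereographic projection, a germ of an admissible hypersurface is the graph of an analytic function $\varphi$ with $\varphi(0)=0$ and $d\varphi(0)=0$.

\begin{proposition}\label{compact}
There is $C=C(m,h)$ such that $|\partial^\alpha\varphi(0)|\le C^{|\alpha|}|\alpha|!$ for all such $\varphi$ and all $\alpha$.
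\end{proposition}

\begin{proof}
The equations $(\trace A)^2=h^2$ and $|A|^2=m$ are polynomial differential equations for $\varphi$.

\emph{Step 1. Each derivative of a real formal solution at $x_0$ is bounded in terms of its order and of a bound for $x_0,\varphi(x_0),d\varphi(x_0)$.} It suffices to bound each $|\nabla^nA|$ at the base point. Use normal coordinates $x$ and a radially parallel frame $e_a$, with coframe $\theta^a$ and connection forms $\omega^a_b$. Let $F$ be the matrix of $A$ and $\mathcal E=\sum x^i\partial_i$. The structure equations give
$$(\mathcal E+1)\theta^a_i=\delta^a_i+\omega^a_{bi}x^b,\qquad(\mathcal E+1)\omega^a_{bi}=R^a_{bcd}x^c\theta^d_i,$$
where $R$ is expressed through $F$ by the Gauss equation. These recursions define $\theta,\omega,e_a$ for any symmetric matrix $F$ of formal series. They imply $\sum x^a\theta^a_i=x^i$, so $e_a-\partial_a$ is a combination, with formal coefficients, of the rotations $x^i\partial_j-x^j\partial_i$. Write $\Delta A=hB$ as $\Delta_0F=\mathcal N(F)$, with $\Delta_0$ the flat Laplacian.

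Let $J_n$ consist of the formal sums of terms $|x|^{2a}Y_j$ with $a+j\ge n$, where $Y_j$ is a harmonic form of degree $j$. It is an ideal, since $x^iY_j$ has the form $Y_{j+1}+|x|^2Y_{j-1}$. It is preserved by $(\mathcal E+1)^{-1}$ and by rotations, and $\partial_iJ_n\subset J_{n-1}$. The right inverse $G$ of $\Delta_0$ with values divisible by $|x|^2$ maps $J_{n-1}$ into $J_n$. The second order part of $\mathcal N$ comes from
$$e_ae_a-\partial_a\partial_a=(e_a-\partial_a)\partial_a+e_a(e_a-\partial_a),$$
and $\theta,\omega$ are differentiated at most once in $\mathcal N$. Therefore $F$ modulo $J_n$ determines $G\mathcal N(F)$ modulo $J_n$.

Now $F=\sum_jY_j+G\mathcal N(F)$ with harmonic matrix forms $Y_j$. This determines the coefficients of $F$ recursively as polynomials in those of the $Y_j$. Modulo $J_{n+1}$, only $Y_0,\dots,Y_n$ occur. Moreover, a product of coefficients of $Y_{j_1},\dots,Y_{j_p}$ occurs in $G\mathcal N(F)$ only in degrees greater than $j_1+\dots+j_p$.

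For $n\ge1$, apply to $|F|^2=m$ the functional that averages the part of degree $2n$ over the unit sphere. It annihilates $J_{n+1}$. Hence $\|Y_n\|_{L^2}^2$ is a polynomial in the coefficients of $Y_0,\dots,Y_n$, of degree at most one in $Y_n$. Since $|Y_0|^2=m$, each $Y_n$ is bounded by induction.

\emph{Step 2. Reduction to a finite-dimensional system.} We use a classical argument of differential algebra (compare \cite{Tr}). Suppose that, for each $n$, a germ $\varphi^{(n)}$ violates the estimate with $C=n$. Fix a free ultrafilter on $\mathbb N$, to which ``most'' refers. Let $\mathcal R$ be the ring of real polynomials in $x$ and the derivatives $\varphi_\alpha$, modulo those which vanish identically on most $\varphi^{(n)}$. It is a differential integral domain.

Order the $\alpha$ by degree and then lexicographically. Call $\alpha$ \emph{principal} if $\varphi_\alpha$ is algebraic over $x$ and the earlier derivatives. Take a relation of least degree in $\varphi_\alpha$, and let $\sigma_\alpha\ne0$ be its derivative in $\varphi_\alpha$. Differentiating the relation expresses $\sigma_\alpha\varphi_{\alpha+\beta}$, $\beta\ne0$, as a polynomial in $x$ and earlier derivatives.

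By Dickson's lemma there are finitely many principal indices minimal for the product order. Let $\sigma$ be the product of their $\sigma_\alpha$, let $r\ge2$ bound their degrees, and put $z=(x,\varphi_\alpha)_{|\alpha|\le r}$. Then $\mathcal R[1/\sigma]$ is a polynomial ring over its subring $\mathcal R'=\R[z,1/\sigma]$, in the nonprincipal derivatives of order greater than $r$.

Most $\varphi^{(n)}$ satisfy the finitely many relations of $\mathcal R'$ and have $\sigma\not\equiv0$. So $\mathcal R'$ has real points. Every homomorphism $\mathcal R\to\R$ is a formal solution, so by Step 1 there are no free variables. Thus $\mathcal R[1/\sigma]=\mathcal R'$, and the total derivatives are $\sigma^{-p}Z_i$, with polynomial vector fields $Z_i$ in $z$. By induction,
$$\varphi_\alpha=P_\alpha(z)/\sigma^{(p+1)|\alpha|},$$
where $\deg P_\alpha=O(|\alpha|)$, and the moduli of the coefficients of $P_\alpha$ sum to at most $C_1^{|\alpha|}|\alpha|!$. These formulas follow from finitely many of them, so they hold simultaneously for most $\varphi^{(n)}$.

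\emph{Step 3.} Let $\mathcal V$ be the set of real points of $\mathcal R'$ with $|x|,|\varphi|,|d\varphi|\le1$. By Step 1, it is a bounded semialgebraic set on which each $\varphi_\alpha$ is bounded. By uniformization and resolution of singularities \cite{BM}, there are a compact real analytic manifold and an analytic map $\pi$ from it to $\overline{\mathcal V}$, with image containing $\mathcal V$, such that $\sigma\circ\pi$ is locally a monomial times a unit.

A bounded quotient of an analytic function by a monomial is analytic. So all the $\varphi_\alpha\circ\pi$ are holomorphic on finitely many fixed polydiscs. The maximum principle, applied on their distinguished boundaries, gives $|\varphi_\alpha|\le C^{|\alpha|}|\alpha|!$ on $\mathcal V$. For most $n$, the jets of $\varphi^{(n)}$ lie in $\mathcal V$ at a dense set of points near $0$. So the estimate holds at $0$, a contradiction.
\end{proof}

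By Proposition \ref{compact}, every admissible germ extends to a graph over a ball of fixed radius. Analytic continuation therefore extends a connected admissible hypersurface to a complete immersed one. \emph{From now on $M$ is complete, connected and admissible.}

Moreover, every sequence of germs of $M$ subconverges smoothly, after isometries, to an admissible \emph{limit germ}. A continuous function of the principal curvatures attains its supremum over $M$ at the base point of a limit germ, and has a local maximum there. We call this point a \emph{maximum point} of the function, and define minimum points likewise.

\begin{theorem}\label{top}
We have $A\le I$. If $M$ is not standard, then $A<I$ and $t>0$ on $M$. On $M$ or on a limit germ, $t=0$ at a point only if $A^2=I$ there.
\end{theorem}

\begin{proof}
Let $\lambda$ be the largest principal curvature. Extending an eigenvector by radial parallel transport, we get from \eqref{simons} that $\Delta\lambda\ge h(\lambda^2-1)$ in the barrier sense. At a maximum point this gives $\lambda\le1$.

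If $\lambda=1$ somewhere on $M$, then $\lambda\equiv1$ by the strong maximum principle. On an open set where its multiplicity is constant, $N$ is positive on $V^\perp$, and the trace of \eqref{second} shows that $V$ is parallel. The mixed sectional curvatures $1+\lambda_j$ then vanish. So $A^2=I$ there, and by analyticity on $M$. Thus $M$ is standard by Theorem \ref{known}.

Finally, $\trace B=0$ and \eqref{simons} give $t=h\sum(1-\lambda_i)(1+\lambda_i)^2$.
\end{proof}

This proves Theorem \ref{main} d).

\section{The classification of biharmonic hypersurfaces of dimension at most ten}

The algebraic ingredient is the following inequality.

\begin{lemma}\label{cubic}
Let $T$ be a symmetric $3$-tensor. Suppose that $\sum c_i^2=1$ and $\sum_ic_iT_{iil}=0$ for all $l$. Then
$$\sum\big(\q(c_i,c_j,c_l)+2(c_i+c_j+c_l)\big)T_{ijl}^2\le3|T|^2 .$$
\end{lemma}

\begin{proof}
Subtract the left side from the right. For distinct indices, the coefficient of $T_{ijl}^2$ is $2(1-c_i^2-c_j^2-c_l^2)+(c_i+c_j+c_l-1)^2\ge0$.

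Fix $l$, put $z=c_l$ and $x_i=T_{iil}$, and let sums run over indices different from $l$. The components $x_i$ and $x_l$ contribute
$$3(1-z)\Big[\sum(3+z-4c_i)x_i^2+(1-z)x_l^2\Big].$$
If $z>1/\sqrt2$, then $4c_i<3$ and the bracket is nonnegative. Otherwise use
$$0\le\sum_{i<j}(c_ix_j+c_jx_i)^2=(1-z^2)\sum x_i^2+z^2x_l^2-2\sum c_i^2x_i^2 .$$
For $\alpha>0$ we have $4c_i\le2c_i^2/\alpha+2\alpha$, so
$$4\sum c_ix_i^2\le\Big(\frac{1-z^2}\alpha+2\alpha\Big)\sum x_i^2+\frac{z^2}\alpha x_l^2 .$$
Take $\alpha=(1-z)/2$ if $z\le0$, and $\alpha=1+z$ if $0<z\le1/\sqrt2$. The first coefficient is then $3+z$, and the second is at most $1-z$.
\end{proof}

Assume that $M$ is not standard, so $0<H<1$. The following normalization is valid for all $m\ge2$. Put
$$\ep=\frac1{m-1},\quad R=\sqrt{(m-1)(1-H^2)},\quad u=\frac HR,\quad k=(m+1)u,\quad \mu_i=\frac{\lambda_i-H}R .$$
Then $R^{-2}=\ep+u^2$, $\sum\mu_i=0$, $\sum\mu_i^2=1+\ep$ and $|\mu_i|\le1$. Where $t>0$, define
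\begin{gather*}
s=-\frac1t\sum(\mu_i+\mu_j+\mu_l)T_{ijl}^2,\qquad q=\frac1t\sum\q(\mu_i,\mu_j,\mu_l)T_{ijl}^2,\qquad w=\frac{|W|^2}{tR^2},\\
\tau=\frac t{mu(1+\ep)R^4},\qquad Q_i=\mu_i^2+(\tau+2u)\mu_i-\ep,\qquad e=\frac{3|Q|^2}{2mu\tau},\\
\beta=3u+\frac{3h|B|^2}{2tR}.
\end{gather*}
By \eqref{simons}, $Q=R^{-2}B+\tau\mu$ is orthogonal to $(1,\dots,1)$ and to $\mu$. Hence
\begin{equation}\label{beta}
\beta=3u+\tfrac32\tau+(m-1)ue,\qquad \frac{3D}{2tR^2}=e+u(\beta-3u).
\end{equation}
The identities \eqref{PT} and \eqref{hessf} become
\begin{gather}
q+2ks=1+4\ep+(4m+3)u^2+k\beta+e+w,\label{P}\\
\Delta f=2tR(\beta-s),\qquad \sum\mu_if_{ii}=tR(3\ep+2e-q).\label{Hf}
\end{gather}
At a maximum or minimum point of $t=h(h-f)$, the Hessian of $f$ is semidefinite. If $t>0$ there, we obtain
\begin{equation}\label{H}
q=3\ep+2e-2\theta(\beta-s)\quad\text{for some }\theta\in[\min\mu_i,\max\mu_i],
\end{equation}
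with $\beta\ge s$ at a maximum point and $\beta\le s$ at a minimum point.

Lemma \ref{cubic}, with $c_i=(\ep\pm\mu_i)/(1+\ep)$, gives
\begin{equation}\label{L}
q+2|s|\le3 .
\end{equation}
We also have
\begin{equation}\label{w}
w\ge\frac{mu(\beta-3u)}{m+4},\qquad w\ge\frac{mu\tau(s+3\ep)^2}{9(1+\ep)^3}.
\end{equation}
For the first bound, use \eqref{simons} and pair $W$ with the symmetrization of $I\otimes B$, whose squared norm is $\frac{m+4}6|B|^2$. For the second, let $X=\mathrm{diag}(\ep-\mu_i)$. Then $|X|=1+\ep$, and $\langle W,X\otimes X\rangle=t(s+3\ep)/(3R)$ by \eqref{traces}.

\begin{proposition}\label{large}
If $m\le10$, then $k\ge1$ is impossible.
\end{proposition}

\begin{proof}
At a maximum point of $t$ put $\delta=\beta-s\ge0$ and $\delta'=(3-q-2s)/2\ge0$. By \eqref{H}, $\beta=\frac32(1-\ep)-e-\delta'+(1+\theta)\delta$. So \eqref{P} reads
$$w+k\delta'+(k-1)e+\big(k+(2-k)\theta\big)\delta=P(k),$$
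where
$$P(k)=\tfrac32(1-\ep)k-1-\ep-\frac{4m+3}{(m+1)^2}k^2 .$$
Since $|\theta|\le1$, the coefficient of $\delta$ is at least $\min(2k-2,2)\geq0$. For $m\le9$ we have $P(k)\le\frac{21}{16}k-\frac98-\frac{39}{100}k^2<0$, a contradiction.

Let $m=10$, so $P(k)=\frac43k-\frac{10}9-\frac{43}{121}k^2\le(k-1)/5$. As $P(k)\ge0$, we have $1<k<3$. With $z=\delta+\delta'+e$ we get $w+(k-1)z\le P(k)$, so $z\le1/5$. Moreover $\beta\ge s\ge\frac43-z$. By \eqref{beta}, $\tau\ge\frac89-\frac{2k}{11}-(\frac23+\frac{6k}{11})z$. The second bound in \eqref{w} now gives
$$w\ge\frac k5\,\tau\Big(1-\frac65z\Big)\ge\frac k5\Big[\frac89-\frac{2k}{11}-\Big(\frac74+\frac k3\Big)z\Big].$$
Consequently
$$0\ge\frac{10}9-\frac{52}{45}k+\frac{193}{605}k^2-\Big(1-\frac{13}{20}k+\frac{k^2}{15}\Big)z .$$
For $z=0$ and for $z=1/5$, the right side is a positive quadratic in $k$, its discriminant being negative. Being affine in $z$, it is positive, a contradiction.
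\end{proof}

For small $k$ we show that $M$ avoids one value of the smallest principal curvature, and we argue differently on its two sides.

\begin{proposition}\label{small}
If $m\le10$, then $k<1$ is impossible.
\end{proposition}

\begin{proof}
For $m\le3$, \eqref{P} gives $q+2ks>3$, contrary to \eqref{L}. So write $\ep=\frac19+\eta$, with $0\le\eta\le\frac29$. Decimals below are rounded in the direction that preserves the inequalities.

Insert the first bound of \eqref{w} in \eqref{P}. The coefficients of $k\beta$ and $k^2$ become $1+\frac m{(m+1)(m+4)}$ and $\frac{4(m+3)}{(m+1)(m+4)}$. For $4\le m\le10$ this gives
\begin{equation}\label{P1}
q+2ks\ge1+4\ep+(0.337+1.5\eta)k^2+1.064\,k\beta+e .
\end{equation}

By Theorem \ref{top}, $\mu_i\le\xi:=\sqrt{\ep+u^2}-u$. Since $u/\sqrt\ep\ge3k/11$, we have
$$\xi\le3\xi_0\sqrt\ep\le\xi_0(1+4.5\eta),$$
where we may take $\xi_0=1/3$ always, $\xi_0=0.296$ if $k\ge0.44$, and $\xi_0=0.27$ if $k\ge5/6$.

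Let $y=-\min\mu_i\le1$. The function $\q$ is convex in each variable. Evaluating at the vertices of $[-L,\xi]^3$, we get for $y\le L$ and $0\le\omega\le L$
\begin{equation}\label{box}
q+\omega s\le4L\xi+\max\{L^2+\omega(L-2\xi),\ \xi^2+\omega(2L-\xi)\}.
\end{equation}

\emph{Step 1. We have $k<5/6$.} Otherwise put $c=0.32+0.68k\le\min(1,1.064k)$. At a maximum point of $t$, \eqref{H} gives $2(\beta+e)\ge q+2s-3\ep$. So \eqref{P1} yields
$$(1-k)(q-3\ep)+(k-c/2)(q+2s-3\ep)\ge1+\ep+0.337k^2>1.34 .$$
By \eqref{box} with $L=1$, $q\le2.08+4.86\eta$. With \eqref{L}, this bounds the left side by $1.32+0.014k$, a contradiction.

From now on $L=\sqrt3/2$. Put $b=\beta/3-u>0$. The trace-free matrix $R^{-2}B+b\mu$ has squared norm $b^2(1+\ep)$, so its eigenvalues are at most $b$. Thus $y^2-2uy-\ep\le b(1+y)$, whence $\beta\ge3(y^2-\ep)/(1+y)$. In particular,
\begin{equation}\label{betaL}
\beta\ge1.027-1.608\eta>0.66\qquad\text{where }y\ge L .
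\end{equation}
Where $y\le L$, \eqref{box} gives
\begin{equation}\label{box1}
q\le1.905+5.2\eta,\qquad q+s/2\le2.005+5.45\eta .
\end{equation}

\emph{Step 2. We have $y\ne L$ on $M$.} Suppose $\mu_1=-y=-L$ at a point. Write $\mu_i=\ep L+\zeta_i$ for $i\ge2$, so that $\sum\zeta_i=0$ and $|\zeta|^2=(1+\ep)/4$. Okumura's inequality \cite{Ok} gives
$$\Big|\sum\zeta_i^3\Big|\le\frac{m-3}{\sqrt{(m-1)(m-2)}}\,|\zeta|^3\le0.435\,|\zeta|^2 .$$
As $Q\perp\mu$, we have $\tau+2u=-\sum\mu_i^3/(1+\ep)$. Substitution gives
$$Q_1=\frac14\Big(\frac34+\frac\ep2+L\frac{\sum\zeta_i^3}{|\zeta|^2}\Big)\ge0.1072+\frac\eta8,\qquad \tau=\frac{L^2-\ep-Q_1}L-2u\le0.614-\frac{2k}{11}.$$
The two orthogonality relations of $Q$ imply $|Q|^2\ge4(1+\ep)Q_1^2$. Therefore
\begin{equation}\label{elow}
e\ge\frac{6(1+2\ep)Q_1^2}{k\tau}\ge\Big(\frac{0.137}k+0.04\Big)(1+3.9\eta).
\end{equation}
If $k\le1/4$, then \eqref{P1} and \eqref{box1} give $e\le0.561+1.45\eta$, contrary to \eqref{elow}. If $k\ge1/4$, then \eqref{box1} and \eqref{L} give $q+2ks\le3-2(1-k)(0.663-3.64\eta)$. By \eqref{P1} and \eqref{betaL},
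$$e\le0.23+0.234k-0.337k^2+(3.28-5.56k)\eta .$$
This also contradicts \eqref{elow}, because $k(0.19+0.234k-0.337k^2)<0.133$ and $k(3.28-5.56k)<0.49$ for $k>0$.

\emph{Step 3. We have $y<L$ on $M$.} Otherwise $y>L$ on $M$, by connectedness. Consider a minimum point of $t$; there $y\geq L$. If $t=0$ there, then $A^2=I$ and $y^2=\frac{m-j}{j(m-1)}$, where $j$ is the multiplicity of $-1$. This forces $j=1$ and $k=\frac{(m+1)(m-2)}{2(m-1)}>1$. So $t>0$ and $s\ge\beta>0.66$.

The expression $2ks-1.064k\beta-0.337k^2$ is then increasing in $k\le5/6$, and \eqref{P1} implies
$$q+\tfrac53s\ge1.234+4\ep+0.8866\beta+e .$$
Put $\vartheta=1/(6+6\sqrt\ep)\ge\frac18-\frac\eta7$. By \eqref{H}, $e\ge\vartheta\big(q-3\ep-2\sqrt\ep(s-\beta)\big)$. Hence
$$(1-\vartheta)(q+2s)\ge1.234+(4-3\vartheta)\ep+(1.2199-2\vartheta)\beta .$$
With \eqref{L} and \eqref{betaL} we get $0\le0.069-2\eta-0.612\vartheta$, which is false.

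\emph{Step 4. We have $k<0.44$.} Otherwise \eqref{box} gives $q+0.56s\le1.929+4.66\eta$. Combining this with \eqref{L},
\begin{equation}\label{corner}
q+\omega s\le3-(2-\omega)(0.743-3.24\eta)\qquad\text{for }0.56\le\omega\le2 .
\end{equation}
Put $c=(k+0.028)/\sqrt3$, so that $2c\le1$ and $2cL\le1.064k$. At a maximum point of $t$, \eqref{H} gives $2(L\beta+e)\ge q+2Ls-3\ep$. So \eqref{P1} yields
$$(1-c)(q-3\ep)+(k-0.028)s\ge1+\ep+(0.337+1.5\eta)k^2 .$$
The ratio $(k-0.028)/(1-c)$ lies in $[0.56,2]$. By \eqref{corner},
$$0\le(0.03+0.062k-0.337k^2)+(2.52-5.24k-1.5k^2)\eta .$$
Both brackets are negative for $k\ge0.44$, a contradiction.

\emph{Step 5.} The eigenvalues of the Ricci tensor are $m-1+h\lambda_i-\lambda_i^2$, with $R(u-L)\le\lambda_i\le1$. This concave function of $\lambda_i$ is positive at $1$. At the other end its value, divided by $R^2$, is
$$\tfrac14-(m-2)Lu+2(m-1)u^2\ge\tfrac14-0.63k+0.148k^2>0 .$$
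By Myers' theorem, $M$ is compact. Since $A$ is divergence free, both expressions in \eqref{Hf} have integral zero. The averages with weight $t$ therefore satisfy $\bar\beta=\bar s$ and $2\bar e=\bar q-3\ep$. So \eqref{P} gives $\bar q+2k\bar s\ge2+5\ep>2.55+5\eta$. But \eqref{box1} and \eqref{L} give
$$q+2ks\le(1-k)(1.905+5.2\eta)+3k\le2.39+5.2\eta ,$$
a contradiction.
\end{proof}

Propositions \ref{large} and \ref{small} prove Theorem \ref{main} b).

\section{The classification of biharmonic hypersurfaces with at most four distinct principal curvatures}

We may now assume $m\ge11$, and we suppose that $M$ is not standard. Rings of convergent power series are factorial. So the characteristic polynomial of $A$ factors as $\prod\chi_n^n$, where the $\chi_n$ are monic with analytic coefficients, and $\prod\chi_n$ has simple roots on an open dense set $M_0$. In particular, the multiplicities are the same throughout $M_0$, and hypotheses a) and c) of Theorem \ref{main} pass to the complete extension.

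\begin{lemma}\label{half}
A principal curvature of multiplicity $n\ge(m-3)/2$ cannot tend to a limit $\lambda\le-1$ along a sequence in $M_0$.
\end{lemma}

\begin{proof}
By \eqref{PT}, at each point some triple with $T_{ijl}\ne0$ has $\Psi:=\q_{ijl}-2h\sigma_{ijl}\ge14$. Its indices do not all belong to the given eigenspace. Pass to the limit along a subsequence, and put $p_i=1-\lambda_i\ge0$ and $z=3-h$.

Since $\sum p_i=m-h\le2n+z$ and $n\ge4$, we have $0\le z<3$ and $1-\lambda\le2+z/4$, and all the other $p_i$ are at most $z$. So, after a permutation, $(p_i,p_j,p_l)\in[0,p]^2\times[0,z]$ with $p=2+z/3$. The function
$$\Psi=\q(p_i,p_j,p_l)+(8-2z)(p_i+p_j+p_l)+6z-21$$
is convex in each variable. Its values at the vertices are
\begin{gather*}
11+\tfrac{10}3z-\tfrac43z^2,\qquad 11+\tfrac{10}3z-\tfrac{11}3z^2,\qquad -1+6z-\tfrac59z^2,\\
-1+10z-\tfrac{20}9z^2,\qquad -21+14z-z^2,\qquad 6z-21 .
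\end{gather*}
All are less than $14$ on $[0,3]$, a contradiction.
\end{proof}

\begin{lemma}\label{kernel}
Let $\lambda$ be an analytic function on $M$ which is, on $M_0$, a principal curvature of multiplicity at least $(m-3)/2$, with eigendistribution $V$. Then it is impossible that at each point of $M_0$ some unit $X\in V$ satisfies $T(X,V^\perp,V^\perp)=0$.
\end{lemma}

\begin{proof}
For such $X$, the trace of \eqref{second} and \eqref{leafhess} give
$$h(\lambda^2-1)=\Delta\lambda-2\langle N\nabla\lambda,\nabla\lambda\rangle=\Delta\lambda+2\nabla^2\lambda(X,X).$$
As $M$ is complete with bounded curvature, Omori's principle \cite{Om} provides points with $\lambda\to\inf\lambda$ and $\nabla^2\lambda\ge-o(1)$. We may take them in $M_0$. Since $\lambda<1$, we get $\inf\lambda\le-1$, contrary to Lemma \ref{half}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} c)]
On $M_0$ there is a principal curvature $\lambda$ of multiplicity $n\ge m-d>m/2$. Then $\chi_n$ is linear, so $\lambda$ is analytic on $M$. Also $n<m$, as $M$ is not umbilical. For $X\in V$, the restriction of $T(X,\cdot,\cdot)$ to $V^\perp$ is symmetric and trace-free. Such forms span a space of dimension less than $d(d+1)/2\le n$. So the restriction vanishes for some unit $X$, contrary to Lemma \ref{kernel}.
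\end{proof}

Suppose from now on that $M$ has at most four distinct principal curvatures. By c) with $d=3$, at least two of them are multiple on $M_0$. We index the distinct ones as $\lambda_a$, with eigendistributions $V_a$, multiplicities $n_a$ and operators $N_a$.

\begin{lemma}\label{constant}
On $M_0$, all the principal curvatures are constant along every $V_a$ with $n_a\ge2$.
\end{lemma}

\begin{proof}
With at most three distinct principal curvatures, this follows from the constancy of $h$, $|A|^2$ and $\lambda_a$ along $V_a$. So let there be four.

\emph{Their multiplicities are not all equal.} Otherwise $m\ge12$ and, in the notation of Section 5, the four values $\mu_a$ have sum $0$ and sum of squares $4\ep$. If $T_{ijl}\ne0$, at most two of the indices lie in one eigenspace. Hence $\mu_i^2+\mu_j^2+\mu_l^2\le7\ep$ and $(\mu_i+\mu_j+\mu_l)^2\le11\ep$. So $q\le14\ep-s^2$ and $s^2\le11\ep$ on $M_0$, and by continuity at a maximum point of $t$. There $s\le\beta$, and \eqref{P} gives
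$$(m+3)\ep\le q+(m+1)us-(4m+3)u^2\le14\ep+\frac{m-14}{16}s^2 ,$$
which is impossible.

Now let $\lambda=\lambda_4$ be multiple, $V=V_4$ and $N=N_4$. Let $x$ be the position vector and $\nu$ the unit normal. The map $\psi=\lambda x+\nu$ is constant on the leaves of $V$. Let $Z,Z'$ be sections of $V^\perp$ which project to the local leaf space. By the Codazzi equation, $\hat Z=(\lambda-A)Z$ is parallel in $V^\perp$ along the leaves. Differentiating $\langle x,Z'\psi\rangle=Z'\lambda$ gives
$$\langle N\hat Z,\hat Z'\rangle=ZZ'\lambda-\langle x,ZZ'\psi\rangle .$$
So along a leaf, in a parallel frame, $N$ is an affine function of $x$.

The eigenvalues of $N$ on $V^\perp$ are $1/u_a$, where $u_a=\lambda-\lambda_a$, $a\le3$. On the leaf, $\sum n_au_a=c_1$ and $\sum n_au_a^2=c_2>0$ are constant. Suppose that the $u_a$ vary along a circular arc in the leaf, with angle $\alpha$. Then none of them is constant. The $1/u_a$ cannot all be trigonometric polynomials in $\alpha$, since $\alpha\to\ii\infty$ would give $c_2=0$.

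If $n_1,n_2,n_3$ are distinct, the squarefree factorization of the characteristic polynomial of $N$ over $\C[e^{\pm\ii\alpha}]$ shows that they are trigonometric polynomials, a contradiction.

If $n_1=n_2\ne n_3$, it shows that $1/u_3$ and $1/(u_1u_2)$ are trigonometric polynomials. But
$$2n_1^2u_1u_2=(c_1-n_3u_3)^2+n_1n_3u_3^2-n_1c_2 .$$
The right side has a nonzero root $u_3$, which is attained at some complex $\alpha$. This is again a contradiction.

Finally let $n_1=n_2=n_3$. This number is at least $2$ and differs from $n_4$. By the previous case, the principal curvatures are constant along $V_1,V_2,V_3$. So $X=\nabla\lambda_1\in V$, and we may assume $X\neq0$. For sections $Y,Z$ of two different ones among $V_1,V_2,V_3$, the equation $d\lambda_1([Y,Z])=0$ gives $T(X,Y,Z)=0$. Thus the three eigenspaces of $N$ are parallel along an integral curve of $X$. The points of the leaf where $N$ is scalar on each of these three fixed subspaces form its intersection with an affine subspace. This intersection contains the curve, hence a circular arc tangent to $X$. On that arc the $1/u_a$ are nonconstant trigonometric polynomials, a contradiction.
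\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a)]
By Theorem \ref{known} and analyticity, the principal curvatures are not all constant on any open set. By Lemma \ref{constant}, one or two of them are simple.

\emph{One simple principal curvature.} Call it $\kappa$, with unit principal field $E$. On some open set $E$ is proportional to a nonzero gradient, so $E^\perp$ is integrable. This gives $T(E,Y,Z)=0$ for $Y,Z$ in different multiple eigenspaces. Also $\nabla_EE=0$, since $\kappa$ is constant along $E^\perp$. Hence $\nabla_YE=\omega_aY$ on each multiple $V_a$, for some function $\omega_a$. The Codazzi and Riccati equations along $E$ are \eqref{system}. By Proposition \ref{ode} b), the principal curvatures are constant, a contradiction.

\emph{Two simple principal curvatures.} Let them be $\lambda_3,\lambda_4$, with unit fields $X_3,X_4$ spanning the plane $\Pi$. For unit $X\in V_a$ and $Y\in V_b$, $a\ne b$, equations \eqref{ricci} and \eqref{second} give
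\begin{multline}\label{gauss}
(\lambda_a-\lambda_b)(1+\lambda_a\lambda_b)=\nabla^2\lambda_a(Y,Y)-\nabla^2\lambda_b(X,X)\\
+2\langle(N_b-N_a)T(X,Y),T(X,Y)\rangle .
\end{multline}
Take $(a,b)=(3,2)$. By \eqref{leafhess} and Lemma \ref{constant},
\begin{equation}\label{indep}
\frac{|T(X_3,Y)^{V_1}|^2}{(\lambda_1-\lambda_2)(\lambda_1-\lambda_3)}+\frac{T(X_3,X_4,Y)^2}{(\lambda_4-\lambda_2)(\lambda_4-\lambda_3)}
\end{equation}
is independent of the unit vector $Y\in V_2$.

Next take $(a,b)=(1,2)$. Then $T(X,Y)\in\Pi$, and the form $\Phi=\langle(N_2-N_1)\cdot,\cdot\rangle$ is nondegenerate on $\Pi$. Equation \eqref{gauss} becomes
$$(\lambda_1-\lambda_2)(1+\lambda_1\lambda_2)+\Phi(\nabla\lambda_1,\nabla\lambda_2)=2\Phi\big(T(X,Y),T(X,Y)\big).$$
Since $\max(n_1,n_2)>2$, we have $T(X,Y)=0$ for some unit $X,Y$. So both sides vanish for all $X,Y$.

We claim that $T(V_1,V_2)=0$. Otherwise its values span a $\Phi$-null line $\ell$ at some point. The $\Pi$-component of $[X,Y]$ is $(N_2-N_1)T(X,Y)$, and $d\lambda_a([X,Y])=0$. So all the $\nabla\lambda_a$ lie in $\ell$, and $\lambda_1\lambda_2=-1$. As $A<I$, we may assume $\lambda_1<-1$. Lemma \ref{half} gives $n_1<(m-3)/2$, that is, $n_2\ge n_1+2$.

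Hence some unit $Y\in V_2$ satisfies the $n_1+1$ linear conditions $T(V_1,Y)=0$ and $T(X_3,X_4,Y)=0$. So \eqref{indep} vanishes for every $Y$. Since $\Phi$ is indefinite, exactly one simple principal curvature lies between $\lambda_1$ and $\lambda_2$. Label it $\lambda_3$. Both denominators in \eqref{indep} are then positive, so $\ell$ is orthogonal to $X_3$. But $X_4$ is not $\Phi$-null. The claim follows.

Now \eqref{indep} shows that $T(X_3,X_4,Y)^2$ is constant on the unit sphere of $V_2$, hence zero. The same holds for $V_1$. Thus $T(V_a,V_a^\perp,V_a^\perp)=0$ on $M_0$ for $a=1,2$. Relabel so that $n_1\ge n_2$, whence $n_1\ge(m-2)/2$.

The distribution $V_1^\perp$ is totally geodesic, and $V_1$ is constant in $\R^{m+2}$ along it. So the linear span of $V_1$ along one of its leaves is locally independent of the leaf. It is orthogonal to $\lambda_1x+\nu$, which is constant on each leaf. Therefore $\lambda_1=-\langle\nu,v\rangle/\langle x,v\rangle$ locally, for a constant vector $v$. This quotient is meromorphic on $M$ and is a root of the monic polynomial $\chi_{n_1}$, so it is analytic on $M$. This contradicts Lemma \ref{kernel}.
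\end{proof}

\begin{remark}
By Theorems \ref{cmc} and \ref{top}, what remains of the conjecture of \cite{BMO} is the following assertion for $m\ge11$: a complete hypersurface of $\s^{m+1}$ with constant $H>0$ and $|A|^2=m$ has a principal curvature equal to $1$ at some point.
\end{remark}

\end{document}
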